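\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Generic scattering in the energy space]{The threshold for generic scattering of finite energy solutions to the defocusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing, energy-subcritical equation $iu_t+\Delta u=|u|^\alpha u$ on $\R^d$ for data of finite energy and possibly infinite mass. For $\alpha\ge\frac4d$ every such solution of finite mass is known to scatter. We show that without the mass the answer is governed by the exponent $\frac2{d-1}$. If $\alpha>\frac2{d-1}$, every solution has a well-defined radiation field, the scattering data form a dense $G_\delta$ set, and scattering solutions are stable uniformly in time. If $\alpha\le\frac2{d-1}$, the generic solution does not scatter. In particular, finite energy does not imply scattering for any $\alpha\ge4$ on the line, or for the cubic equation in the plane. For $d\ge3$ the dichotomy holds for all short-range subcritical powers. The planar case rests on an almost conservation law for the local energy.
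\end{abstract}
\maketitle

\section{Introduction}

We consider the defocusing Cauchy problem
\begin{equation}\label{nls}
\left\{\begin{array}{ll}
iu_t+\Delta u=|u|^\alpha u,& x\in\R^d,\ t\in\R,\\
u(0)=u_0\in X,&
\end{array}\right.
\end{equation}
where $\alpha>0$ and $(d-2)\alpha<4$. Here $r=\alpha+2$, and
$$X=\{u\in L^r(\R^d):\nabla u\in L^2(\R^d)\},\qquad \|u\|_X=\|\nabla u\|_2+\|u\|_r,$$
is the Banach space of all functions with finite energy
$$E(u)=\frac12\int|\nabla u|^2dx+\frac1r\int|u|^rdx.$$
The mass $\|u\|_2^2$ is allowed to be infinite. The problem is globally well-posed in $X$ and the energy is conserved. We set
$$W(t)=e^{-it\Delta}\nabla u(t).$$
We say that $u$ \emph{scatters} if, as $t\to+\infty$, $W(t)$ converges in $L^2$ and $\|u(t)\|_r\to0$. We say that $u$ is \emph{stable} if $\sup_{t\ge0}\|u_n(t)-u(t)\|_X\to0$ for every sequence of solutions with $u_n(0)\to u(0)$ in $X$. The question we address is whether finite energy implies scattering.

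Under an additional assumption at low frequencies the theory is well developed. For $u_0\in H^1$, scattering was proved by Ginibre and Velo \cite{gv2} for $\alpha>\frac4d$ and $d\ge3$, and by Nakanishi \cite{nak} for $\alpha>\frac4d$ and $d=1,2$. The case $\alpha=\frac4d$ follows from the work of Dodson \cite{dod}. If also $xu_0\in L^2$, scattering holds for all $\alpha>\frac2d$ \cite{gv1,ty,bgtv}, and it fails for $\alpha\le\frac2d$ \cite{bar}. Recent work has lowered the regularity to every $s$ above scaling for the algebraic mass-supercritical equations in two and three dimensions \cite{sz,wang}, still with finite mass. For radial solutions of the cubic equation in $\R^3$ it has reached the critical space $\dot H^{1/2}$ \cite{csswz}.

For the energy-critical power the mass plays no role \cite{ckstt2}. For subcritical powers, however, the energy is supercritical at large length scales, and the Morawetz and pseudoconformal functionals behind the results above are not controlled on $X$. The Cauchy problem in spaces of this kind is studied in \cite{cor,bco}, but we know of no earlier work on the scattering of general solutions in $X$. For the corresponding question for the wave equation see \cite{shen}.

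We determine the behavior of the generic solution, in the sense of Baire, in every dimension and for every subcritical power $\alpha\ge\frac4d$. For $d\ge3$ we cover all the short-range powers.

\begin{thm}\label{main}
Let $(d-2)\alpha<4$. Assume that $\alpha>\frac2d$ if $d\ge3$, and that $\alpha\ge\frac4d$ if $d=1,2$.
\begin{enumerate}
\item Suppose $(d-1)\alpha>2$. For every $u_0\in X$, $W(t)$ converges weakly in $L^2$ to a limit $W_+$, and
\begin{equation}\label{defect}
\lim_{t\to\infty}\Big(\frac12\|W(t)-W_+\|_2^2+\frac1r\|u(t)\|_r^r\Big)=E(u_0)-\frac12\|W_+\|_2^2.
\end{equation}
The data whose solutions scatter form a dense $G_\delta$ subset of $X$, and every scattering solution is stable.
\item Suppose $(d-1)\alpha\le2$. The data for which $W(t)$ converges in $L^2$ form a meager subset of $X$. Moreover, no nonzero solution for which $e^{-it\Delta}u(t)$ converges in $H^1$ is stable.
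\end{enumerate}
\end{thm}

\begin{rem}
Part (2) contains all $\alpha\ge4$ for $d=1$ and the cubic equation for $d=2$. Thus the theorems of Nakanishi and Dodson for these equations become false when the mass assumption is removed. Part (1) contains all the other subcritical powers $\alpha\ge\frac4d$, for example the quintic equation in $\R^2$ and the cubic equation in $\R^3$. In that range we do not decide whether \emph{every} solution scatters.
\end{rem}

The threshold comes from a simple count. A cloud of radius $\lambda$ and height $\lambda^{-1/\alpha}$ acts as a potential of size $\lambda^{-1}$. It changes by a unit amount the phase of a wave that crosses it at unit speed, and its energy is about $\lambda^{d-1-2/\alpha}$. If $(d-1)\alpha<2$, a perturbation of arbitrarily small energy can therefore change the scattering state completely. At the endpoint the same effect is obtained by spreading the cloud over many dyadic scales.

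Part (1) rests on the fact that $W(t)$ converges weakly \emph{uniformly} on sets of bounded energy. This makes the right side of \eqref{defect} an upper semicontinuous function of $u_0$. For $d\ge3$ the uniformity follows from the dispersive estimate. In the plane a free wave decays only like $t^{-1}$, and that argument fails by a logarithm. We recover a power of $t$ in two steps. First we show that the local energy, truncated in frequency, is almost conserved. This limits the number of places where $u$ can be large during a given time interval. Then we cut out of the free wave the rays that pass through these places, and integrate by parts on the removed piece.

Several of the tools are borrowed. The radiation field is defined as a weak limit as in Tao \cite{tao}. Almost conservation of a truncated energy is the idea of the $I$-method \cite{ckstt1}. The cloud is a small dispersion approximate solution of the kind used in \cite{cct}. The passage from long time instability to generic behavior by Baire's theorem appears, for another equation, in \cite{gg}.

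Section 2 fixes the notation and collects the known results that we use. In Section 3 we construct the flow on $X$. In Section 4 we prove the uniform decay estimate, and in Section 5 we prove Theorem \ref{main}.

\section{Notation}

We write $A\lesssim B$ for $A\le CB$. The constants may always depend on $d$ and $\alpha$. We put $\langle f,g\rangle=\int f\cdot\bar g\,dx$, $\langle t\rangle=1+|t|$ and $D=-i\nabla$. The operator $P_{\le K}$ has a smooth radial symbol with values in $[0,1]$, equal to $1$ for $|\xi|\le K$ and to $0$ for $|\xi|\ge2K$. We set $P_{>K}=1-P_{\le K}$.

The space $C_c^\infty$ is dense in $X$. Indeed, a cutoff at radius $R$ produces an additional error $O(R^{-1+d(1/2-1/r)}\|u\|_r)$ in the gradient, and $d(\frac12-\frac1r)<1$.

Let $F(a)=|a|^\alpha a$, so that
$$F'(a)b=(1+\tfrac\alpha2)|a|^\alpha b+\tfrac\alpha2|a|^{\alpha-2}a^2\bar b.$$
We use the elementary inequalities
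\begin{align}
|F(a+b)-F(a)|&\lesssim|a|^\alpha|b|+|b|^{\alpha+1},\label{F1}\\
|F(a+b)-F(a)-F'(a)b|&\lesssim|b|^{\alpha+1}+1_{\alpha>1}|a|^{\alpha-1}|b|^2,\label{F2}\\
|F(a+b)-F(a)-F(b)|&\lesssim|a|^\alpha|b|+1_{\alpha>1}|a||b|^\alpha.\label{F3}
\end{align}
If $\alpha\le1$, then $|s^\alpha-1|\le|s-1|$ for $s\ge0$, and hence
\begin{equation}\label{F4}
\big|\Im\big((F(a+b)-F(a))\bar b\big)\big|=\big||a+b|^\alpha-|a|^\alpha\big|\,|\Im(a\bar b)|\le|a|^\alpha|b|^2.
\end{equation}

A pair $(p_1,p_2)$ is \emph{admissible} if $\frac2{p_1}+\frac d{p_2}=\frac d2$ and $p_1>2$. We let $q$ be the exponent for which $(q,r)$ is admissible. We recall the dispersive and Strichartz estimates \cite{caz} and the local smoothing estimate \cite{cs,sj,vega}.

\begin{prop}\label{linear}
For $2\le p\le\infty$ we have $\|e^{it\Delta}\phi\|_p\lesssim|t|^{-d(1/2-1/p)}\|\phi\|_{p'}$. If $(p_1,p_2)$ and $(p_3,p_4)$ are admissible and $t_0\in I$, then
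$$\|y\|_{L^{p_1}(I;L^{p_2})}\lesssim\|y(t_0)\|_2+\|(i\partial_t+\Delta)y\|_{L^{p_3'}(I;L^{p_4'})+L^1(I;L^2)}.$$
If $\hat\phi$ vanishes for $|\xi|\le\Lambda$ and $Q$ is a unit cube, then
$$\|e^{it\Delta}\phi\|_{L^2(\R\times Q)}\lesssim\Lambda^{-1/2}\|\phi\|_2.$$
\end{prop}

We also use the following facts about solutions of finite mass.

\begin{prop}\label{known}
Let $(d-2)\alpha<4$.
\begin{enumerate}
\item If $u_0\in H^1$, then \eqref{nls} has a global solution $u\in C(\R;H^1)$. It conserves mass and energy, and $\nabla u\in L^q_{loc}(\R;L^r)$. If $u_0\in H^2$, then $u\in C(\R;H^2)\cap C^1(\R;L^2)$.
\item If $\alpha>\frac2d$, $u_0\in H^1$ and $xu_0\in L^2$, then $e^{-it\Delta}u(t)$ converges in $H^1$ to some $u_+$ as $t\to\infty$.
\end{enumerate}
\end{prop}

For (1) see \cite{caz}. Statement (2) is classical for $\alpha\ge\frac4d$, see \cite{gv1} and \cite[Chapter 7]{caz}, and is the main result of \cite{bgtv} for $\frac2d<\alpha<\frac4d$. Free $H^1$ waves tend to zero in $L^r$. So whenever $e^{-it\Delta}u(t)\to u_+$ in $H^1$, the solution scatters in our sense and
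\begin{equation}\label{Eplus}
\|\nabla u_+\|_2^2=2E(u_0).
\end{equation}

\section{The flow in the energy space}

The results of this section are standard in nature, compare \cite{cor}. We include the proofs because we need continuity in the norm of $X$.

\begin{lem}\label{diff}
Let $I=[0,T]$, and let $u$ and $U$ have norm at most $A$ in $L^\infty(I;X)$. Suppose that $u$ solves the equation in \eqref{nls}, and that $(i\partial_t+\Delta)U=F(U)+\rho$ with $\rho\in L^1(I;L^2)$. Put $\phi=u(0)-U(0)$. Then
$$\|u-U-P_{\le1}\phi\|_{L^\infty(I;L^2)}\le C(A,T)\big(\|\phi\|_X+\|\rho\|_{L^1(I;L^2)}\big).$$
\end{lem}

\begin{proof}
The function $y=u-U-P_{\le1}\phi$ satisfies $\|y(0)\|_2\lesssim\|\nabla\phi\|_2$ and
$$(i\partial_t+\Delta)y=F(u)-F(U)-\rho-\Delta P_{\le1}\phi.$$
Since $L^{r'}\subset H^{-1}$, we have $y_t\in L^1H^{-1}$. Together with $\nabla y\in L^\infty L^2$ this gives $y\in L^\infty H^1$. By \eqref{F1},
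$$\|F(u)-F(U)\|_{r'}\lesssim A^\alpha(\|y\|_r+\|\phi\|_r).$$
We apply the Strichartz estimate in $L^\infty L^2\cap L^qL^r$ on a subinterval $J$. The term containing $y$ comes with the factor $A^\alpha|J|^{1-2/q}$, and is absorbed if $J$ is short. Iteration proves the lemma.
\end{proof}

\begin{prop}\label{gwp}
For each $u_0\in X$ there is a unique solution $u\in C(\R;X)$ of \eqref{nls}. It conserves the energy, and $(t,u_0)\mapsto u(t)$ is continuous from $\R\times X$ to $X$.
\end{prop}

\begin{proof}
Lemma \ref{diff} gives uniqueness in $L^\infty_{loc}(\R;X)$. Let $u_n$ be the solutions with data in $C_c^\infty$ converging to $u_0$ in $X$. By Lemma \ref{diff} and the Gagliardo--Nirenberg inequality, $u_n$ is Cauchy in $C([-T,T];L^r)$ for each $T$. The limit $u$ is a solution with $E(u(t))\le E(u_0)$. Solving backwards from time $t$ and using uniqueness, we obtain equality.

Now let $u_n(0)\to u_0$ be any convergent sequence in $X$, and let $t_n\to t$. The same argument gives $u_n(t_n)\to u(t)$ in $L^r$. Hence the gradients converge weakly in $L^2$. Their norms converge by conservation of energy, so they converge strongly.
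\end{proof}

We finish with a local bound for an $H^1$ solution of energy at most $E$. We have $\|\nabla F(u)\|_{r'}\lesssim\|u\|_r^\alpha\|\nabla u\|_r$. So the absorption argument of Lemma \ref{diff}, applied to $\nabla u$, gives
\begin{equation}\label{locstr}
\|\nabla u\|_{L^{p_1}(I;L^{p_2})}\le C(E,p_1)
\end{equation}
for every admissible pair and every interval with $|I|\le1$. The constant does not depend on the mass.

\section{The uniform decay estimate}

In this section we prove the main estimate of the paper.

\begin{thm}\label{decay}
Let $(d-1)\alpha>2$ and $(d-2)\alpha<4$. There is $\gamma>0$ with the following property. Let $E>0$ and $\hat\Psi\in C_c^\infty(\R^d;\C^d)$. Then every solution with energy less than $E$ satisfies
$$|\langle W(t_2)-W(t_1),\Psi\rangle|\le C(E,\Psi)\,T^{-\gamma},\qquad 1\le T\le t_1\le t_2\le2T.$$
\end{thm}

By Proposition \ref{gwp} we may assume that $u_0\in C_c^\infty$, which justifies the computations below. In this section the constants depend on $E$ and $\Psi$, and on nothing else about $u$. We write
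$$v=\nabla u,\qquad f=\nabla F(u),\qquad Z=e^{it\Delta}\Psi.$$
Then $(i\partial_t+\Delta)v=f$, $|f|\lesssim|u|^\alpha|v|$, and
\begin{equation}\label{duh}
\langle W(t_2)-W(t_1),\Psi\rangle=-i\int_{t_1}^{t_2}\langle f,Z\rangle\,dt.
\end{equation}

\subsection{The estimate in three and more dimensions}
If $\alpha\le2$, define $p\in[2,\infty]$ by $\frac1p=\frac12-\frac\alpha r$. Then
$$|\langle f,Z\rangle|\lesssim\|u\|_r^\alpha\|v\|_2\|Z\|_p\lesssim t^{-d\alpha/r},$$
and $d\alpha/r>1$ is the same as $(d-1)\alpha>2$.

If $\alpha>2$, then $d=3$. Since $|u|^\alpha\le|u|^{r/2}+|u|^{r-1}$, we have $\|f\|_1\lesssim1+\|v\|_r$. By \eqref{locstr} and the bound $\|Z\|_\infty\lesssim t^{-3/2}$, the right side of \eqref{duh} is $O(T^{-1/2})$. This proves Theorem \ref{decay} for $d\ge3$.

\subsection{Almost conservation of the local energy in two dimensions}
For the rest of the section $d=2$ and $\alpha>2$. By the Gagliardo--Nirenberg inequality, $\|u(t)\|_p\lesssim1$ for each $p\in[r,\infty)$. Since $2\alpha>r$, this and \eqref{locstr} give, for $|I|\le1$,
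\begin{equation}\label{basic}
\|F(u)\|_{L^\infty L^2}+\|f\|_{L^\infty L^1}\lesssim1,\qquad
\|f\|_{L^1(I;L^2)}\lesssim\|u\|_{L^\infty L^{4\alpha}}^\alpha\|v\|_{L^4(I\times\R^2)}\lesssim1.
\end{equation}
Below, $Q$ ranges over the unit squares of the integer lattice. We first show that high frequencies interact weakly with $u$.

\begin{lem}\label{high}
Let $\Lambda\ge1$, $P=P_{\le\Lambda}$ and $\tilde v=(1-P^2)v$. If $|I|\le1$, then
$$\big\||u|^\alpha\tilde v\big\|_{L^2(I\times\R^2)}\lesssim\Lambda^{-\frac1{16\alpha}}.$$
\end{lem}

\begin{proof}
Let $K=\Lambda^{1/(8\alpha)}$. Bernstein's inequality gives $\|P_{>K}u\|_{4\alpha}\lesssim K^{-1/(2\alpha)}$, so
$$\big\||P_{>K}u|^\alpha\tilde v\big\|_{L^2(I\times\R^2)}\lesssim K^{-1/2}\|v\|_{L^4(I\times\R^2)}\lesssim K^{-1/2}.$$

For the low frequencies we use Bernstein's inequality in the form
$$\Big(\sum_Q\sup_Q|\phi|^{2\alpha}\Big)^{\frac1{2\alpha}}\lesssim K^{1/\alpha}\|\phi\|_{2\alpha}\lesssim K\|\phi\|_2,\qquad\operatorname{supp}\hat\phi\subset\{|\xi|\le2K\}.$$
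The equation and \eqref{basic} give $\|P_{\le K}u_t\|_2\lesssim K$. Fix $t_0\in I$. We apply the first inequality to $P_{\le K}u(t_0)$ and the second to $P_{\le K}u_t$, and integrate in time. This yields
$$\sum_Q\sup_{I\times Q}|P_{\le K}u|^{2\alpha}\lesssim K^{4\alpha}.$$
By local smoothing, Duhamel's formula and \eqref{basic}, we have $\|\tilde v\|_{L^2(I\times Q)}\lesssim\Lambda^{-1/2}$ for every $Q$. Therefore
$$\big\||P_{\le K}u|^\alpha\tilde v\big\|_{L^2(I\times\R^2)}\lesssim K^{2\alpha}\Lambda^{-1/2}=\Lambda^{-1/4},$$
and the lemma follows.
\end{proof}

Fix $\chi\in C_c^\infty(\R^2)$ with $0\le\chi\le1$ and $\chi=1$ for $|x|\le3$. For $R\ge1$ let $P=P_{\le\sqrt R}$, and define
$$E_j(t)=\int\chi\Big(\frac xR-j\Big)\Big(\frac12|Pv|^2+\frac1r|u|^r\Big)dx,\qquad j\in\Z^2.$$
Clearly
\begin{equation}\label{sumE}
\sum_jE_j(t)\lesssim1.
\end{equation}

\begin{prop}\label{acl}
Let $\sigma=\frac1{32\alpha}$. For all $j$, $s$ and $t$,
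$$|E_j(t)-E_j(s)|\lesssim\langle t-s\rangle R^{-\sigma}.$$
\end{prop}

\begin{proof}
Write $\chi_j=\chi(\frac xR-j)$. Integration by parts gives
\begin{align*}
\frac d{dt}\,\frac12\int\chi_j|Pv|^2&=\Im\langle\chi_jPf,Pv\rangle+O\big(R^{-1}\|Pv\|_2\|\nabla Pv\|_2\big),\\
\frac d{dt}\,\frac1r\int\chi_j|u|^r&=-\Im\int\chi_j\overline{F(u)}\Delta u=-\Im\langle\chi_jf,v\rangle+O\big(R^{-1}\|F(u)\|_2\|v\|_2\big).
\end{align*}
Both errors are $O(R^{-1/2})$. Hence
$$E_j'(t)=\Im\langle f,[P,\chi_j]Pv\rangle-\Im\langle f,\chi_j(1-P^2)v\rangle+O(R^{-1/2}).$$
The kernel of $P$ has width $R^{-1/2}$, so
$$\|[P,\chi_j]Pv\|_\infty\lesssim R^{-3/2}\|Pv\|_\infty\lesssim R^{-1}.$$
By \eqref{basic}, the first term is $O(R^{-1})$. The second is $O\big(\||u|^\alpha(1-P^2)v\|_2\big)$. By Lemma \ref{high} with $\Lambda=\sqrt R$, its integral over a unit interval is $O(R^{-\sigma})$.
\end{proof}

\subsection{The estimate in two dimensions and the proof of Theorem \ref{decay}}
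By \eqref{basic} we may assume that $T$ is large. Set
$$R=T^{1/4},\qquad\tau=R^{\sigma/2},\qquad\eta=R^{-\sigma/4}.$$
Since $\hat\Psi$ has compact support, there is $B=B(\Psi)$ such that $|Z(t,x)|\lesssim T^{-2}$ for $T\le t\le2T$ and $|x|>BT$. Call a unit square $Q$ \emph{heavy at time $t$} if $\int_Q|u(t)|^r\ge\eta$, and \emph{light} otherwise. Call $(t,x)$ a \emph{heavy point} if $|x|\le BT$ and $x$ lies in a square that is heavy at time $t$.

We divide $[t_1,t_2]$ into $O(T/R^2)$ intervals of length at most $R^2$. By \eqref{duh}, it is enough to show on each such interval $I$ that
\begin{equation}\label{goal}
\Big|\int_I\langle f,Z\rangle\,dt\Big|\lesssim\frac{R^2}T\,T^{-\gamma}.
\end{equation}

\textbf{Step 1. The rays through the heavy points.}
Let $J\subset I$ be an interval of length at most $\tau$, with left endpoint $s$. Suppose that $Q$ is heavy at a time $t\in J$. Choose $j$ so that $Q$ lies in the disc of radius $3R$ about $Rj$. Then $E_j(t)\ge\eta/r$. Since $\tau R^{-\sigma}=\eta^2$ and $T$ is large, Proposition \ref{acl} gives $E_j(s)\ge\eta/(2r)$. By \eqref{sumE}, only $O(1/\eta)$ indices $j$ have this property. For a heavy point $(t,x)$ with $x\in Q$,
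$$\Big|\frac xt-\frac{Rj}s\Big|\le\frac{BT\tau}{T^2}+\frac{3R}T\lesssim\frac RT.$$

We cover $I$ by $O(R^2/\tau)$ intervals $J$. It follows that the values of $x/t$ at all the heavy points with $t\in I$ lie in $n$ squares of side $R/T$, where
\begin{equation}\label{count}
n\lesssim\frac{R^2}{\tau\eta}=R^{2-\sigma/4}.
\end{equation}
Mollifying the indicator function of a neighborhood of these squares, we obtain $\zeta\in C_c^\infty$ with $0\le\zeta\le1$ that equals $1$ on them and satisfies
$$|\operatorname{supp}\zeta|\lesssim n(R/T)^2,\qquad|\nabla^k\zeta|\lesssim(T/R)^k\quad(k=1,2).$$
Put $\varphi(t,x)=\zeta(x/t)$. Then $\varphi=1$ at every heavy point with $t\in I$, and
\begin{equation}\label{phi}
\varphi_t+\frac xt\cdot\nabla\varphi=0,\qquad\|\nabla^k\varphi(t)\|_2\lesssim\sqrt n\,R^{1-k}\quad(k=0,1,2).
\end{equation}

\textbf{Step 2. Contribution of $(1-\varphi)Z$.}
Let $a_Q=\|u\|_{L^r(Q)}+\|\nabla u\|_{L^2(Q)}$. Then $\sum_Qa_Q^r\lesssim1$, and $\|u\|_{L^{4\alpha}(Q)}\lesssim a_Q$ by Sobolev embedding. On a light square, interpolation between $L^r$ and $L^{4\alpha}$ bounds $\|u\|_{L^{2\alpha}(Q)}$ by a multiple of a positive power of $\eta$. Since $2\alpha>r$, there is $\theta>0$ such that
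$$\sum_{Q\text{ light}}\|u\|_{L^{2\alpha}(Q)}^{2\alpha}\lesssim\sup_{Q\text{ light}}\|u\|_{L^{2\alpha}(Q)}^{2\alpha-r}\sum_Qa_Q^r\lesssim\eta^{2\theta}.$$
A point where $\varphi\ne1$ either lies in a light square or has $|x|>BT$. Hence the Cauchy--Schwarz inequality, \eqref{basic} and the bound $\|Z\|_\infty\lesssim T^{-1}$ give
\begin{equation}\label{light}
\int_I|\langle f,(1-\varphi)Z\rangle|\,dt\lesssim\frac{R^2}T\big(\eta^\theta+T^{-1}\big).
\end{equation}

\textbf{Step 3. Contribution of $\varphi Z$.}
By the transport equation in \eqref{phi},
$$(i\partial_t+\Delta)(\varphi Z)=Z\Delta\varphi+2\nabla\varphi\cdot\Big(\nabla-\frac{ix}{2t}\Big)Z.$$
The function $(\nabla-\frac{ix}{2t})Z=(2it)^{-1}e^{it\Delta}(x\Psi)$ is $O(T^{-2})$ in $L^\infty$. Therefore
$$\|\varphi Z\|_2\lesssim\frac{\sqrt n\,R}T,\qquad\|(i\partial_t+\Delta)(\varphi Z)\|_2\lesssim\frac{\sqrt n}{RT}.$$
We write $f=(i\partial_t+\Delta)v$ and integrate by parts on $I\times\R^2$. Using $\|v\|_2\lesssim1$, $|I|\le R^2$ and \eqref{count}, we get
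\begin{equation}\label{heavy}
\Big|\int_I\langle f,\varphi Z\rangle\,dt\Big|\lesssim\frac{\sqrt n\,R}T\lesssim\frac{R^2}T\,R^{-\sigma/8}.
\end{equation}
The bounds \eqref{light} and \eqref{heavy} give \eqref{goal}, and Theorem \ref{decay} is proved.\qed

\section{Proof of the main theorem and remaining questions}

\subsection{Proof of part (1)}
We sum Theorem \ref{decay} over dyadic values of $T$. The functions $\Psi$ allowed there are dense in $L^2$, and $\|W(t)\|_2^2\le2E(u_0)$. So there is $W_+\in L^2$ such that, for every $\Psi\in L^2$,
\begin{equation}\label{unif}
\langle W(t),\Psi\rangle\to\langle W_+,\Psi\rangle\quad\text{uniformly for $u_0$ in bounded subsets of $X$.}
\end{equation}
Conservation of energy gives, for every $\Psi\in L^2$,
\begin{equation}\label{rel}
\frac12\|W(t)-\Psi\|_2^2+\frac1r\|u(t)\|_r^r=E(u_0)-\Re\langle W(t),\Psi\rangle+\frac12\|\Psi\|_2^2.
\end{equation}
Taking $\Psi=W_+$ proves \eqref{defect}.

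Denote the right side of \eqref{defect} by $\mathcal D(u_0)$. It is nonnegative, and it vanishes exactly when $u$ scatters. By \eqref{unif} and Proposition \ref{gwp}, $\langle W_+,\Psi\rangle$ is a continuous function of $u_0$. Hence $\|W_+\|_2$ is a supremum of continuous functions, and $\mathcal D$ is upper semicontinuous. Thus
$$\{\mathcal D=0\}=\bigcap_{k\ge1}\{\mathcal D<1/k\}$$
is a $G_\delta$ set. It contains $C_c^\infty$ by Proposition \ref{known}, so it is dense.

Finally, suppose that $u$ scatters and $u_n(0)\to u_0$ in $X$. We apply \eqref{rel} to $u_n$, with $\Psi$ equal to the limit $W_+$ of the fixed solution $u$. By \eqref{unif} and Proposition \ref{gwp}, the right side converges, uniformly in $t\ge0$, to the corresponding quantity for $u$. That quantity tends to zero as $t\to\infty$. So for each $\varepsilon>0$ there is $T$ such that $\|u_n(t)-u(t)\|_X\le\varepsilon$ for all $t\ge T$ and all large $n$. On $[0,T]$ we use Proposition \ref{gwp}. This proves stability.\qed

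\subsection{Proof of part (2)}
Here $(d-1)\alpha\le2$ and $\alpha>\frac2d$. Under the assumptions of Theorem \ref{main} there are two cases:
\begin{itemize}
\item[(a)] $d\ge3$, and therefore $\alpha\le1$;
\item[(b)] $d=1$ and $\alpha\ge4$, or $d=2$ and $\alpha=2$.
\end{itemize}
Let $h\ge0$ be a radial function such that $h$ and $h^{1/\alpha}$ belong to $C_c^\infty(\R^d)$. For $\lambda\ge1$ define
$$g(t,x)=\lambda^{-1/\alpha}h(x/\lambda)^{1/\alpha}e^{-i\frac t\lambda h(x/\lambda)},\qquad
\Theta(s,\xi)=\Big(1+\frac\alpha2\Big)\int_0^sh(2s'\xi)\,ds'.$$
Then $ig_t=F(g)$. Fix $S>0$. Since $\frac d2-\frac1\alpha\le\frac12$, we have for $0\le t\le S\lambda$
\begin{equation}\label{g}
\begin{gathered}
\|g\|_\infty^\alpha=\lambda^{-1}\|h\|_\infty,\qquad\|g\|_r^r=\lambda^{d-1-2/\alpha}\int h^{r/\alpha}dx,\\
\|\nabla g\|_2\lesssim\lambda^{-1/2},\qquad\|\Delta g\|_2\lesssim\lambda^{-3/2}.
\end{gathered}
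\end{equation}
The next proposition describes the effect of the cloud $g$ on a scattering solution.

\begin{prop}\label{cloud}
Let $u$ be an $H^1$ solution such that $e^{-it\Delta}u(t)\to u_+$ in $H^1$. Let $u^\lambda$ be the solution with datum $u_0+g(0)$, and let $W^\lambda(t)=e^{-it\Delta}\nabla u^\lambda(t)$. Then, weakly in $L^2$ as $\lambda\to\infty$,
$$W^\lambda(t)\rightharpoonup W(t)\quad\text{for each fixed }t\ge0,\qquad W^\lambda(S\lambda)\rightharpoonup e^{-i\Theta(S,D)}\nabla u_+.$$
\end{prop}

\begin{proof}
By \eqref{g}, the energy of $u^\lambda$ is bounded uniformly in $\lambda$.

\textbf{Step 1. Bounded times.}
The function $g+u$ solves the equation with the error $\Delta g+F(g)+F(u)-F(g+u)$. By \eqref{F3} and \eqref{g}, this error tends to zero in $L^1([0,T];L^2)$ for each $T$. In case (b) we use here that $H^1\subset L^{2\alpha}$. Lemma \ref{diff} with $\phi=0$ gives
\begin{equation}\label{short}
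\|u^\lambda(T)-g(T)-u(T)\|_2\to0.
\end{equation}
Since $\|\nabla g\|_2\to0$, this proves the first assertion.

\textbf{Step 2. An approximate solution.}
Let $0<\varepsilon<1$. Choose $\psi$ with $\hat\psi\in C_c^\infty(\R^d\setminus\{0\})$ and $\|\psi-u_+\|_{H^1}\le\varepsilon$. In this step the constants may depend on $\psi$. The functions $\psi_s=e^{-i\Theta(s,D)}\psi$, $0\le s\le S$, are bounded in the Schwartz class, and so are the functions $\Delta^{-1}\psi_s$. Put $s=t/\lambda$ and $b(t)=e^{it\Delta}\psi_s$. Then
$$(i\partial_t+\Delta)b=\lambda^{-1}(1+\tfrac\alpha2)h(2sD)b.$$

For $k\in\R^d$ we have
$$e^{-it\Delta}\big(e^{ik\cdot x/\lambda}-e^{2isk\cdot D}\big)b=\big(e^{i(k\cdot x+s|k|^2)/\lambda}-1\big)\psi_s(x+2sk),$$
and this has $L^2$ norm $O(\lambda^{-1}(1+|k|)^2)$. Integrating against $\hat h(k)$, we obtain
\begin{equation}\label{b}
(i\partial_t+\Delta)b=(1+\tfrac\alpha2)|g|^\alpha b+O_{L^2}(\lambda^{-2}).
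\end{equation}

The other part of $F'(g)b$ is $m\bar b$, where
$$m=\frac\alpha{2\lambda}h(x/\lambda)e^{-2ish(x/\lambda)}.$$
To account for it we set $c=\frac12m\Delta^{-1}\bar b$. We have $m=O(\lambda^{-1})$, and $m_t$, $\nabla m$, $\Delta m$ are $O(\lambda^{-2})$. Also
$$(i\partial_t+\Delta)\Delta^{-1}\bar b=2\bar b-\overline{(i\partial_t+\Delta)\Delta^{-1}b}=2\bar b+O_{L^2}(\lambda^{-1}).$$
Hence $(i\partial_t+\Delta)c=m\bar b+O_{L^2}(\lambda^{-2})$ and $\|c\|_{H^1}\lesssim\lambda^{-1}$. In particular $F'(g)c=O_{L^2}(\lambda^{-2})$. Together with \eqref{b} this gives
$$(i\partial_t+\Delta)(b+c)=F'(g)(b+c)+O_{L^2}(\lambda^{-2}),\qquad\|b+c\|_\infty\lesssim\langle t\rangle^{-d/2}.$$

Let $U=g+b+c$ and $\rho=(i\partial_t+\Delta)U-F(U)$. By \eqref{F2} and \eqref{g},
$$\|\rho(t)\|_2\lesssim\lambda^{-3/2}+\langle t\rangle^{-d\alpha/2}+1_{\alpha>1}\lambda^{-1+1/\alpha}\langle t\rangle^{-d/2}.$$
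The last term occurs only in case (b). Its integral over $[0,S\lambda]$ is $O(\lambda^{1/\alpha-1/2})$ for $d=1$ and $O(\lambda^{-1/2}\log(2\lambda))$ for $d=2$, so it tends to zero. Moreover $d\alpha/2>1$. Thus we can fix $T$ so large that, for all large $\lambda$,
\begin{equation}\label{small}
\int_T^{S\lambda}\|\rho\|_2\,dt\le\varepsilon,\qquad\int_T^{S\lambda}\|U\|_\infty^\alpha dt\le C_0,\qquad\|u^\lambda(T)-U(T)\|_2\le2\varepsilon.
\end{equation}
The last bound follows from \eqref{short}, the convergence of $e^{-it\Delta}u(t)$, and the fact that $b(T)\to e^{iT\Delta}\psi$. The constant $C_0$ depends on $h$ and $S$, but not on $\varepsilon$ or $\psi$.

\textbf{Step 3. The error on $[T,S\lambda]$.}
The function $y=u^\lambda-U$ solves $(i\partial_t+\Delta)y=F(U+y)-F(U)-\rho$. We claim that, for small $\varepsilon$ and large $\lambda$,
\begin{equation}\label{y}
\sup_{[T,S\lambda]}\|y\|_2\le C_1\varepsilon,
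\end{equation}
where $C_1$ is independent of $\varepsilon$, $\psi$ and $\lambda$.

In case (a), inequality \eqref{F4} gives
$$\frac d{dt}\|y\|_2^2\le2\|U\|_\infty^\alpha\|y\|_2^2+2\|\rho\|_2\|y\|_2,$$
and \eqref{y} follows from \eqref{small} and Gronwall's inequality.

In case (b), let $p=2+\frac4d$, so that $(p,p)$ is admissible. Put $N(J)=\|y\|_{L^\infty(J;L^2)}+\|y\|_{L^p(J\times\R^d)}$. For large $\lambda$, $\|\nabla y\|_2$ is bounded independently of $\varepsilon$ and $\lambda$. Hence
$$\big\||y|^{\alpha+1}\big\|_{L^{p'}(J\times\R^d)}\lesssim N(J)^{p-1}\qquad\text{if }N(J)\le1.$$
For $d=2$ this is immediate, and for $d=1$ it follows from $\|y\|_\infty^2\lesssim\|y\|_2\|y_x\|_2$. If $J=[t_0,t]$ and $N(J)\le1$, then \eqref{F1} and the Strichartz estimate give
$$N(J)\lesssim\|y(t_0)\|_2+\varepsilon+N(J)\int_J\|U\|_\infty^\alpha dt+N(J)^{p-1}.$$
We divide $[T,S\lambda]$ into $O(1+C_0)$ intervals on which the third term can be absorbed. A continuity argument on each of them in turn proves \eqref{y}.

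By \eqref{y} and the choice of $\psi$,
$$\limsup_{\lambda\to\infty}\big\|e^{-iS\lambda\Delta}(u^\lambda-g)(S\lambda)-e^{-i\Theta(S,D)}u_+\big\|_2\le(C_1+1)\varepsilon.$$
Since $\varepsilon$ is arbitrary, the limit is zero. Finally, $\|\nabla g\|_2\to0$ and $W^\lambda$ is bounded in $L^2$, so the second assertion follows.
\end{proof}

We now choose $h$ and $S$. Let $u\ne0$ be as in Proposition \ref{cloud}, put $E_0=E(u_0)$, and let $\delta>0$. For $\xi\ne0$,
$$\lim_{S\to\infty}\Theta(S,\xi)=\frac\kappa{|\xi|},\qquad\kappa=\frac r4\int_0^\infty h(se_1)\,ds.$$
By the Riemann--Lebesgue lemma in the variable $1/|\xi|$ and by \eqref{Eplus},
$$\lim_{\kappa\to\infty}\big\|(e^{-i\kappa/|D|}-1)\nabla u_+\big\|_2^2=2\|\nabla u_+\|_2^2=4E_0.$$
So there is $A>0$ such that every $h$ with $\int_0^\infty h(se_1)\,ds\ge A$ satisfies, for all large $S$,
\begin{equation}\label{jump}
\big\|(e^{-i\Theta(S,D)}-1)\nabla u_+\big\|_2^2\ge3E_0.
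\end{equation}

We claim that such an $h$ can be chosen so that, in addition,
\begin{equation}\label{tiny}
\|g(0)\|_X<\delta\qquad\text{for all large }\lambda.
\end{equation}
If $(d-1)\alpha<2$, then \eqref{tiny} holds for every $h$ by \eqref{g}. We take a large multiple of $e^{-1/(1-|x|^2)}1_{|x|<1}$.

If $(d-1)\alpha=2$, then $d\ge2$ and $\|g\|_r^r=\int h^d$. We take $h=\mu|x|^{-1}\omega(x)^2$ with $\mu>0$. Here $\omega$ is a smooth radial function with values in $[0,1]$, equal to $1$ for $1\le|x|\le e^{A/\mu}$ and supported in $\frac12\le|x|\le2e^{A/\mu}$. Then $h^{1/\alpha}=(\mu/|x|)^{1/\alpha}\omega^{d-1}$ is smooth, $\int_0^\infty h(se_1)\,ds\ge A$, and
$$\int h^d\,dx\lesssim\mu^d(A/\mu+1).$$
The right side tends to zero with $\mu$, which proves the claim.

Since $W(S\lambda)\to\nabla u_+$, Proposition \ref{cloud} and \eqref{jump} give
$$\liminf_{\lambda\to\infty}\|\nabla u^\lambda(S\lambda)-\nabla u(S\lambda)\|_2^2\ge3E_0.$$
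As $\delta$ in \eqref{tiny} is arbitrary, $u$ is not stable.

It remains to prove the category statement. For $k\ge1$ let
$$\mathcal A_k=\big\{u_0\in X:\ \|W(t)-W(t')\|_2^2\le E(u_0)\text{ for all }t,t'\ge k\big\}.$$
These sets are closed by Proposition \ref{gwp}, and their union contains every datum for which $W(t)$ converges in $L^2$. Suppose that some $\mathcal A_k$ has nonempty interior. Then it contains a ball of some radius $\delta$ about a nonzero $u_0\in C_c^\infty$. We may assume that the energy is at most $2E_0$ on this ball, where $E_0=E(u_0)$.

By Proposition \ref{known}, the construction above applies to $u_0$. For each $t'\ge k$ and all large $\lambda$, \eqref{tiny} gives
$$\|W^\lambda(S\lambda)-W^\lambda(t')\|_2^2\le2E_0.$$
We let $\lambda\to\infty$, using Proposition \ref{cloud} and the weak lower semicontinuity of the norm, and then let $t'\to\infty$. We obtain
$$\big\|(e^{-i\Theta(S,D)}-1)\nabla u_+\big\|_2^2\le2E_0,$$
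which contradicts \eqref{jump}. Hence every $\mathcal A_k$ is nowhere dense. This completes the proof of Theorem \ref{main}.\qed

\subsection{Remaining questions}
For $(d-1)\alpha>2$ we have shown that $\mathcal D$ vanishes on a residual set, and we do not know whether it vanishes identically. For $d=1,2$ and $\frac2d<\alpha<\frac4d$ we expect part (2) to remain true. We have not proved this, because neither argument in Step 3 of Proposition \ref{cloud} applies in that range.

\end{document}
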